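\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{say}[theorem]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ddc}{dd^c}
\newcommand{\vol}{\operatorname{vol}}

\title{Projective varieties with parabolic universal cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q30, 14F35, 32U05}
\keywords{universal cover, plurisubharmonic function, Albanese morphism}

\begin{document}

\begin{abstract}
Let $X$ be a normal projective variety with infinite fundamental group. We prove that its universal cover carries a nonconstant bounded plurisubharmonic function, unless a finite \'etale cover of $X$ maps onto a nonzero Abelian variety that accounts for the whole reduced first cohomology of its fundamental group with unitary coefficients. We assume nothing about the linearity, residual finiteness or growth of the group, and we do not use the minimal model program.
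\end{abstract}

\maketitle

\section{Introduction}

The universal cover of a projective curve is compact, parabolic or hyperbolic, and the middle case is governed by the Jacobian. One form of the uniformization problem of Shafarevich \cite[Sec.~IX.4]{Sha74} asks how much of this persists in higher dimension. Call a connected normal complex space \emph{parabolic} if every bounded plurisubharmonic (psh) function on it is constant. Quasi-projective varieties are parabolic. So are complements of closed pluripolar sets in compact manifolds, and all spaces dominated by these.

Two lines of earlier work are relevant.

$\bullet$ Extending work of Nakayama \cite{Nak99}, Claudon, H\"oring and Koll\'ar \cite{CHK13} showed, assuming abundance, that a projective variety with quasi-projective universal cover is a fiber bundle over an Abelian variety up to a finite \'etale cover. The recent proof of Campana's abelianity conjecture \cite{OAI26a} makes this unconditional. The semialgebraic version, conjectured in \cite{KP12}, is proved in \cite{OAI26b}.

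$\bullet$ By a theorem of Varopoulos \cite{VSC92}, the group of a parabolic Galois cover of a compact Riemann surface is almost abelian of rank at most $2$. For bounded harmonic and holomorphic functions on covers in any dimension see \cite{LS84, LZ96}.

The first line rests on the Kobayashi--Ochiai theorem, which excludes varieties of general type. Parabolicity does not exclude them: a double cover of an Abelian surface branched along a smooth ample curve has parabolic universal cover. We show that an Abelian variety is nevertheless always present.

\begin{theorem}\label{main}
Let $X$ be a normal projective variety whose universal cover is parabolic. Then there is a finite \'etale Galois cover $X'\to X$ with the following properties.
\begin{enumerate}
\item The Albanese morphism $X'\to A$ is surjective.
\item Every infinite quotient of $\pi_1(X')$ maps onto $\Z$. In particular, $A$ is a point only if $\pi_1(X)$ is finite.
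\item The reduced cohomology $\overline H{}^1(\pi_1(X'),\cH)$ vanishes for every unitary representation $\cH$, of any dimension, without nonzero invariant vectors.
\end{enumerate}
\end{theorem}

Condition (3) is Shalom's property $H_T$ \cite{Shl04}. For varieties without irregular covers the theorem gives a complete answer.

\begin{corollary}\label{cor}
Let $X$ be a normal projective variety such that $b_1(X')=0$ for every finite \'etale cover $X'\to X$. Then the following are equivalent.
\begin{enumerate}
\item $\pi_1(X)$ is infinite.
\item The universal cover of $X$ carries a nonconstant bounded psh function.
\end{enumerate}
\end{corollary}

This is the class of varieties to which Campana and Claudon had reduced the projective abelianity conjecture; see \cite[Sec.~1]{OAI26a}. Note also that universal covers need not be holomorphically convex \cite{OAI26c}. By (\ref{main}), a noncompact one still carries either a nonconstant Lipschitz holomorphic function or a nonconstant bounded psh function.

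The proof has two parts, both valid for arbitrary Galois covers. The first is a short volume estimate.

\begin{proposition}\label{growth}
The group of a parabolic Galois cover of a compact K\"ahler manifold has subexponential growth.
\end{proposition}

This says nothing about groups of intermediate growth. It does show that the group is amenable, so an infinite one acts on a Hilbert space without fixed points. The main work is to control such actions, through the following analog of the Bloch--Ochiai theorem.

\begin{theorem}\label{hilbert}
Let $X$ be a smooth projective variety and $Y\to X$ a parabolic Galois cover with group $\Gamma$. Let $\Gamma$ act on a complex Hilbert space $\cH$ by complex affine isometries, and let $f:Y\to\cH$ be an equivariant holomorphic map whose image lies in no proper closed affine subspace.

Then $\dim\cH\le\dim X$, the map $f$ is a submersion at a general point, and a finite index subgroup of $\Gamma$ acts on $\cH$ by translations.
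\end{theorem}

\begin{say}[The method]
On a parabolic cover, the Monge--Amp\`ere equation produces closed positive currents of bidimension $(1,1)$ for which a fixed ball has arbitrarily small capacity compared with its mass (\ref{recurrent}). Lelong's monotonicity formula suggests that such a current must follow straight lines of $\cH$ at infinity. The image of $f$ may well contain lines, so no pointwise inequality can exclude this. We use instead random psh functions that are very negative on cones (\ref{transient}). In infinite dimension these come from a Gaussian version of Siu's bigness criterion \cite{Siu93}, proved by counting von Neumann dimensions in the manner of \cite{Ati76}.

Holomorphic forms with Hilbert coefficients, and the fibrations they define, go back to Mok \cite{Mok00}. Our reduction (\ref{reduction}) is of this kind. Discreteness of monodromy followed by a volume bound is also the strategy of \cite{OAI26a}.
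\end{say}

\begin{say}[What remains open]\label{open}
If $X'\to A$ is surjective and $\pi_1(X')\to\pi_1(A)$ has finite kernel, then the universal cover is parabolic. We expect that these are the only examples, but we do not prove that the kernel is always finite. It is finite if $A$ is a point, by (\ref{main}), and if $\pi_1(X)$ is linear or solvable, by (\ref{linear}). Any further example would have as fundamental group a finitely presented group of intermediate growth that virtually has property $H_T$.
\end{say}

\section{Closed currents on parabolic covers}

In this section $(X,\omega)$ is a compact K\"ahler manifold of dimension $n$ and $Y\to X$ is an infinite connected Galois cover with group $\Gamma$. We write $\ddc=i\partial\bar\partial$ and $\omega_u=\omega+\ddc u$. The letters $c,C$ denote positive constants that may change from line to line.

We use the Bedford--Taylor calculus \cite{BT76, BT82} for smooth functions of finitely many locally bounded quasi-psh functions. For such functions and a closed positive current $S$ of bidimension $(1,1)$, put
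\[
|\partial a|^2=i\partial a\wedge\bar\partial a,\qquad
\langle a,b\rangle=\operatorname{Re}(i\partial a\wedge\bar\partial b)\wedge S,\qquad
\cE_S(a)=\int_Y\langle a,a\rangle .
\]
The chain rule and the Cauchy--Schwarz inequality hold, and $\int a\,\ddc b\wedge S=-\int\langle a,b\rangle$ if $a$ has compact support.

\begin{say}[Envelopes]\label{envelopes}
Smoothing the distance to a point gives an exhaustion function $r\ge 0$ on $Y$ with bounded gradient and Hessian. Take a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Given $t>0$ and a compact set, the function $-t\chi(r/R)$ is, for $R\gg0$, $\omega$-psh, compactly supported and equal to $-t$ on that set. We call it a \emph{barrier}.

For a nonempty open set $U\Subset Y$ put
\[
v_t=\sup\{u:\ u\le 0 \text{ is $\omega$-psh on $Y$ and } u\le -t \text{ on } U\}.
\]
This function is $\omega$-psh. It lies above a barrier, so $-t\le v_t\le0$ and $v_t$ has compact support. By balayage, $\omega_{v_t}^n=0$ on $\{v_t<0\}\setminus\overline U$. For $t\ge1$, the comparison principle and the Chern--Levine--Nirenberg inequality give
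\[
\int_{\{v_t<0\}}\omega^n\le\int_{\{v_t<0\}}\omega_{v_t}^n\le\int_{\overline U}\omega_{v_t}^n\le Ct^n.
\tag{\ref{envelopes}.1}
\]
\end{say}

\begin{lemma}\label{flat}
Assume that $Y$ is parabolic. For every nonempty open $U\Subset Y$, compact $K\subset Y$ and $\delta>0$ there is a $t_0$ with the following property. If $t\ge t_0$ and $u\le0$ is $\omega$-psh with $u\le -t$ on $U$, then $u\le-(1-\delta)t$ on $K$.
\end{lemma}

\begin{proof}
The function $v_t/t$ is the largest $(\omega/t)$-psh function that is $\le0$ on $Y$ and $\le-1$ on $U$. As $t\to\infty$ it therefore decreases to a bounded psh function, which must be the constant $-1$. By Dini's lemma for upper semicontinuous functions, the convergence is uniform on $K$. Finally $u\le v_t$.
\end{proof}

For the rest of the section, $f:Y\to\cH$ is a holomorphic map to a Hilbert space that has bounded derivative and is an immersion at a general point. Put
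\[
\rho=|f|^2,\qquad \theta=\ddc\rho,\qquad \varphi=\log\rho,\qquad
\alpha=\ddc\varphi,\qquad Q=|\partial\varphi|^2 .
\]
On $\{f\ne0\}$ we have $\theta/\rho=\alpha+Q$. The semipositive forms $\alpha$ and $Q$ measure the angular and the radial part of $df$. Fix a small coordinate ball $B\subset Y$ such that, near $\overline B$, the map $f$ is an immersion and neither $f$ nor $\partial\rho$ vanishes.

\begin{proposition}\label{recurrent}
Assume that $Y$ is parabolic and let $E\subset B$ be a compact set of positive measure. For every $\varepsilon>0$ there is a bounded, compactly supported $\omega$-psh function $v$ such that $S=\omega_v^{n-1}$ satisfies
\[
\cE_S(v)<\varepsilon\int_E v^2\,Q\wedge S .
\]
\end{proposition}

\begin{proof}
Choose a continuous function $0\le\vartheta\le1$ with compact support in $B$ and equal to $1$ near $E$. For $\lambda>0$ let $\mathcal P_\lambda$ be the set of bounded $\omega$-psh functions $u\le0$ with $\omega_u^n\ge\lambda\vartheta\,\omega^n$.

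This set has a compactly supported member. Indeed, $u_1=b\log\frac{1+\rho}{R+\rho}$ is bounded and negative for $R>1$, and
\[
\ddc u_1\ge b\,(1+\rho)^{-2}\theta-bR^{-1}\theta .
\]
So $u_1\in\mathcal P_\lambda$ if we take first $b$ and then $R$ large. The maximum of $u_1$ and a barrier that lies below $u_1$ near $\overline B$ is as required.

The set $\mathcal P_\lambda$ is stable under maxima and regularized increasing limits. Hence it has a largest element $v$, and $v$ has compact support. Solving the Dirichlet problem on small balls in $\{v<0\}$ gives other members of $\mathcal P_\lambda$ that are $\ge v$. Thus
\[
\omega_v^n=\lambda\vartheta\,\omega^n\quad\text{on }\{v<0\}.
\]
Put $H=-\sup_Bv$ and $\tau=\int_B\omega_v\wedge\omega^{n-1}$. The constants below do not depend on $\lambda$.

Write $\omega_v=\ddc\Phi$ on $B$ and let $\Phi_j$ be regularizations by convolution. Near $E$, the complex Hessian $M_j$ of $\Phi_j$ satisfies $\det M_j\ge c\lambda$; see \cite[Thm.~5.7]{BT76} or \cite[Sec.~1]{EGZ11}. Also $\int_E\operatorname{tr}M_j\le C\tau$. This gives $\tau\ge c\lambda^{1/n}$. Moreover, on $E$,
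\[
Q\wedge(\ddc\Phi_j)^{n-1}\ge c\,\frac{\det M_j}{\operatorname{tr}M_j}\,\omega^n .
\]
By Cauchy--Schwarz the integral of the right side over $E$ is at least $c\lambda/\tau$. Since $E$ is compact, weak convergence gives
\[
\int_Ev^2\,Q\wedge S\ge c\,\lambda H^2/\tau .
\tag{\ref{recurrent}.1}
\]

Take balls $B\Subset B'\Subset B''$. An $\omega$-psh function $u\le0$ on $B''$ satisfies $\|u\|_{L^1(B')}\le C(1+|\sup_Bu|)$, and this norm controls the mass of $\omega_u$ on $B$. For $u=v$ we get $\tau\le C(1+H)$. Hence $H\to\infty$ as $\lambda\to\infty$. Now fix $\delta>0$. By (\ref{flat}), for $\lambda\gg0$ we may take $u=v+(1-\delta)H$, which gives $\tau\le C(1+\delta H)$. Therefore $\tau/H\to0$. Finally,
\[
\cE_S(v)=\int(-v)\,\ddc v\wedge S\le\int(-v)\,\omega_v^n
=\lambda\int(-v)\vartheta\,\omega^n\le C\lambda(1+H).
\]
Comparing with (\ref{recurrent}.1) and letting $\lambda\to\infty$ proves the claim.
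\end{proof}

Next we give a condition on $f$ that forces the opposite inequality.

\begin{definition}\label{cones}
The map $f$ \emph{has enough cones} if there are constants $0<c_1<c_2$ and $p>0$, a probability space $(\Omega,\mathbb P)$, and measurable families of holomorphic functions $\ell_x$ and of functions $w_x\le0$ on $Y$, for $x\in\Omega$, such that
\begin{enumerate}
\item $\psi_x:=w_x+c_1\rho-|\ell_x|^2$ is psh,
\item $w:=\E\,w_x$ is not identically $-\infty$,
\item $\mathbb P\bigl(|\ell_x(y)|^2\ge c_2\rho(y)\bigr)\ge p$ for every $y\in Y$, and
\item $\E\,|\lambda\ell_x(y)+d\ell_x(\xi)|^2\le C\,|\lambda f(y)+df(\xi)|^2$ for all $\lambda\in\C$, $y\in Y$, $\xi\in T_yY$.
\end{enumerate}
\end{definition}

In the applications $\ell_x$ is a random linear function of $f$, so $\psi_x\le-c\rho$ on the preimage of a random cone. Note that $w+c_1\rho$ is psh, being an average of psh functions bounded above by $c_1\rho$. In particular $w$ is locally integrable.

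\begin{proposition}\label{transient}
Assume that $f$ has enough cones. Let $E\subset\{f\ne0\}$ be a compact set on which $w$ is bounded. Then there is a constant $C$ such that
\[
\int_Ea^2\,Q\wedge S\le C\,\cE_S(a)
\]
for every $S=\omega_v^{n-1}$ with $v$ bounded and $\omega$-psh, and every bounded, compactly supported quasi-psh function $a$.
\end{proposition}

\begin{proof}
Write $\cE=\cE_S(a)$. No constant below depends on $a$ or $S$. Fix a smooth function $\beta\ge0$ supported in $[0,1]$ with $\int\beta=1$, and put
\[
u_\sigma=\exp(e^{-\sigma}w),\qquad
N(\sigma,t)=\int a^2u_\sigma\,\beta(\varphi-t)\,Q\wedge S,\qquad m(t)=N(t,t).
\]
The weight $u_\sigma\le1$ increases with $\sigma$. Thus $m(t)$ is the radial mass of $a^2S$ where $\rho\approx e^t$, discounting the part that is too close to the poles of $w$. We show that it grows exponentially, up to an error $C\cE$.

{\it Step 1: Monotonicity.} We claim that, for $t-T\le s\le t\le\sigma+1$,
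\[
N(\sigma,s)+\int_{\{s+1\le\varphi\le t\}}a^2u_\sigma\,\alpha\wedge S\le C\,N(\sigma,t)+C_T\,\cE,
\tag{\ref{transient}.1}
\]
where $C$ does not depend on $T$.

Let $G=\max\{e^{-\sigma}(w+c_1\rho),-j\}$ and $U=e^G$. The function $G$ is psh and locally bounded. On $\{\varphi\le t+1\}$ we have $U\le C$, and as $j\to\infty$ the function $U$ decreases to a limit between $u_\sigma$ and $Cu_\sigma$. So it suffices to prove the claim with $U$ in place of $u_\sigma$, uniformly in $j$. Put $M(s)=\int a^2U\beta(\varphi-s)\,Q\wedge S$.

Let $k$ be the function on $\mathbb R$ that vanishes on $[t+1,\infty)$ and has $k'=\int_s^t\beta(\cdot-\tau)\,d\tau$. Then $-T\le k\le0$ and $0\le k'\le1$, with $k'=1$ on $[s+1,t]$. The function $K=k(\varphi)$ is smooth on $Y$, and
\[
\ddc K=k'(\varphi)\,\alpha+\bigl(\beta(\varphi-s)-\beta(\varphi-t)\bigr)Q .
\]
Integrating by parts twice,
\[
\int a^2U\,\ddc K\wedge S
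=\int a^2K\,\ddc U\wedge S+2\int aK\langle a,U\rangle-2\int aU\langle a,K\rangle .
\]
Since $K\le0$ and $\ddc U\ge U|\partial G|^2$, the first two terms on the right add up to at most $\int|K|U\langle a,a\rangle\le CT\cE$. By Cauchy--Schwarz the third is at most $\frac1{2T}\int_s^tM(\tau)\,d\tau+CT\cE$. With $M^*=\sup_{[t-T,t]}M$ we obtain
\[
M(s)+\int a^2Uk'(\varphi)\,\alpha\wedge S\le M(t)+\tfrac12M^*+CT\cE .
\]
This holds for all $s\in[t-T,t]$. Hence $M^*\le2M(t)+CT\cE$, and (\ref{transient}.1) follows.

{\it Step 2: A Hardy inequality.} Let $A=a\,\zeta(\varphi)$, where $\zeta$ is smooth with compact support in $(-\infty,t]$. We claim that
\[
\int A^2u_t\,e^{w/\rho}\,Q\wedge S\le C\int u_t\bigl(|\partial A|^2+A^2\alpha\bigr)\wedge S .
\tag{\ref{transient}.2}
\]
We use the following standard estimate. If $F$ is bounded and psh near the support of a compactly supported function $A_1$, then
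\[
\int A_1^2e^F\bigl(\tfrac12|\partial F|^2+\ddc F\bigr)\wedge S\le2\int e^F\langle A_1,A_1\rangle .
\tag{\ref{transient}.3}
\]
To see it, integrate $A_1^2\,\ddc e^F\wedge S$ by parts and apply Cauchy--Schwarz.

Fix $c'\in(c_1,c_2)$ and a smooth $0\le\chi\le1$ that is $0$ on $[0,c']$ and $1$ on $[c_2,\infty)$. Put $\chi_x=\chi(|\ell_x|^2/\rho)$. Near the support of $A\chi_x$ we have $\psi_x\le-c\rho$. The same holds for $\psi=\max\{\psi_x,-j'\}$ if $j'\gg0$. There the function $G_1=\varphi-\log(-\psi)$ is bounded and psh, and
\[
\rho/|\psi_x|\le e^{G_1}\le C,\qquad \ddc G_1\ge|\partial\log(-\psi)|^2 .
\]
Take $G$ and $U$ as in Step 1, with $\sigma=t$. From $\varphi=(G_1+G)-G+\log(-\psi)$ we get
\[
Q\le3\bigl(|\partial(G_1+G)|^2+|\partial G|^2+\ddc(G_1+G)\bigr).
\]
Apply (\ref{transient}.3) with $A_1=A\chi_x$, once for $F=G_1+G$ and once for $F=G$. This gives
\[
\int A^2\chi_x^2\,\frac{\rho}{|\psi_x|}\,U\,Q\wedge S\le C\int U\bigl(|\partial A|^2+A^2|\partial\chi_x|^2\bigr)\wedge S ,
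\]
with $C$ independent of $x$. We now take expectations.

We have $\partial(|\ell_x|^2/\rho)=\rho^{-1}\bar\ell_x\,(d\ell_x-\ell_x\partial\varphi)$, and $|\ell_x|^2\le c_2\rho$ wherever $\partial\chi_x\ne0$. By (\ref{cones}.4), the form $\E|\partial\chi_x|^2$ is at most a constant times $\rho^{-1}|df-f\partial\varphi|^2=\alpha$.

On the event in (\ref{cones}.3) we have $\chi_x=1$ and $|\psi_x|\le|\ell_x|^2+|w_x|$. By Cauchy--Schwarz,
\[
\E\Bigl(\chi_x^2\,\frac\rho{|\psi_x|}\Bigr)\ge\frac{p^2}{C+|w|/\rho}\ge c\,e^{w/\rho}.
\]
Letting $j\to\infty$ proves (\ref{transient}.2).

{\it Step 3: Iteration.} Let $t=s+T$ with $T>6$, and use (\ref{transient}.2) with $\zeta=\int_{s+2}^{t-2}\beta(\cdot-\tau)\,d\tau$. The right side is at most
\[
C\Bigl(\cE+N(t,s+2)+N(t,t-2)+\int_{\{s+1\le\varphi\le t\}}a^2u_t\,\alpha\wedge S\Bigr)\le C\,m(t)+C_T\cE
\]
by (\ref{transient}.1). For the left side, let $s+3\le\tau\le t-3$. On the support of $\beta(\varphi-\tau)$ we have $\zeta(\varphi)=1$ and $u_te^{w/\rho}\ge u_\tau^2\ge u_{\tau-1}$. So the left side is at least $\int_{s+3}^{t-3}N(\tau-1,\tau)\,d\tau$. By (\ref{transient}.1) again,
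\[
m(s)\le N(\tau-1,s)\le C\,N(\tau-1,\tau)+C_T\cE .
\]
Altogether $(T-6)\,m(s)\le C\,m(s+T)+C_T\cE$, with $C$ independent of $T$. Fixing $T$ large, we get
\[
m(s)\le\tfrac12m(s+T)+C\cE\quad\text{for every } s.
\]
As $a$ has compact support, $m(t)=0$ for $t\gg0$. Hence $m(s)\le2C\cE$ for every $s$. Both $\varphi$ and $w$ are bounded on $E$, so integrating over a bounded interval of values of $s$ finishes the proof.
\end{proof}

\begin{corollary}\label{criterion}
If $f$ has enough cones, then $Y$ is not parabolic.
\end{corollary}

\begin{proof}
Since $w$ is locally integrable, it is bounded on some compact set $E\subset B$ of positive measure. If $Y$ were parabolic, (\ref{recurrent}) would contradict (\ref{transient}) with $a=v$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Proposition \ref{growth}]
We may assume that the group $\Gamma$ is infinite. Fix a finite symmetric generating set $\Sigma$ and a small ball $U\subset Y$ with pairwise disjoint translates. Let $0<\delta<1$, and let $t_0\ge1$ be given by (\ref{flat}) for $K=\bigcup_{s\in\Sigma}s\overline U$.

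Apply (\ref{flat}) to translates of an $\omega$-psh function $u\le0$. We see that if $u\le-t$ on $\gamma U$ and $t\ge t_0$, then $u\le-(1-\delta)t$ on $\gamma sU$ for all $s\in\Sigma$. Thus, for $t=t_0(1-\delta)^{-r}$, the function $v_t$ is negative on $\gamma U$ for every $\gamma$ of word length at most $r$. By (\ref{envelopes}.1) there are at most $Ct_0^n(1-\delta)^{-nr}$ such elements. Since $\delta$ is arbitrary, the growth is subexponential.
\end{proof}

We use repeatedly that a finitely generated linear or solvable group of subexponential growth is almost nilpotent \cite{Mil68, Wol68, Tit72}.

For a holomorphic map $f:Y\to\cH$, let $Y^\circ$ be the open set where $df$ has maximal rank, and put
\[
\mathcal T(f)=\bigcap_{y\in Y^\circ}df(T_yY)\subset\cH .
\]
This is the space of translations tangent to the image. By the identity theorem, it is enough to intersect over any nonempty open subset of $Y^\circ$.

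\begin{proof}[Proof of Theorem \ref{hilbert}]
By (\ref{growth}), $\Gamma$ has subexponential growth. Let $\pi$ be the linear part of the action. The orthogonal projection of $f$ to a closed $\pi$-invariant subspace again satisfies the assumptions. We may replace $\Gamma$ by a finite index subgroup whenever convenient.

{\it Step 1: Weakly mixing representations.} Suppose that $\cH\ne0$ has no nonzero finite dimensional invariant subspace. Then $\mathcal T(f)=0$. By (\ref{reduction}) we may assume that $f$ is an immersion at a general point. Its derivative is bounded, by equivariance. By (\ref{gauss}) it has enough cones, which contradicts (\ref{criterion}).

{\it Step 2: Finite dimensional actions are almost by translations.} Suppose that $\dim\cH<\infty$. The image of $\Gamma$ in the affine group is almost nilpotent. So $\pi(\Gamma)$, a subgroup of a unitary group, is almost abelian. We may thus assume that $\pi$ is a sum of characters.

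Consider one summand, with coordinate $f_1:Y\to\C$, and suppose that its character has infinite order. An almost nilpotent group of isometries of $\C$ cannot contain both a rotation of infinite order and a nontrivial translation. Hence $\Gamma$ acts on $\C$ through an abelian group and fixes a point $z_0$. Then the psh function $|f_1-z_0|^2$ descends to $X$, so $f_1$ is constant. This contradicts our assumption on the image of $f$. Thus all the characters have finite order, and we may assume that $\pi$ is trivial.

{\it Step 3: Translations.} Suppose that $\dim\cH<\infty$ and $\pi$ is trivial. We claim that $\mathcal T(f)=\cH$, so that $f$ is a submersion at a general point. If not, project to $\mathcal T(f)^\perp$. We then have $\cH\ne0$ and $\mathcal T(f)=0$. By (\ref{reduction}) we may assume that $f$ is an immersion at a general point.

For a unit vector $\xi$ put $\ell_\xi=(f,\xi)$. The form $\theta-\ddc|\ell_\xi|^2$ descends to $X$ and is semipositive. It is positive at the points of $Y^\circ$ where $\xi\notin df(T_yY)$. Hence its class is big \cite{DP04}. The big cone is open and the unit sphere is compact, so there is a $0<c_1<1$ such that the class of $c_1\theta-\ddc|\ell_\xi|^2$ is big for every $\xi$. Thus there are quasi-psh functions $w_\xi\le0$ on $X$ such that $w_\xi+c_1\rho-|\ell_\xi|^2$ is psh on $Y$.

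Take $c_2\in(c_1,1)$ and a finite set $\Omega$ of unit vectors such that every unit vector $\xi'$ satisfies $|(\xi',\xi)|^2\ge c_2$ for some $\xi\in\Omega$. With the uniform measure on $\Omega$, the map $f$ has enough cones. This contradicts (\ref{criterion}).

{\it Step 4: The general case.} By Steps 2 and 3, every finite dimensional invariant subspace of $\cH$ has dimension at most $\dim X$. So there is a largest one. Its orthogonal complement is zero by Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\tilde X$ be the universal cover. Take a projective resolution $X^r\to X$ and put $Y=X^r\times_X\tilde X$. This is a connected Galois cover of $X^r$ with group $\pi_1(X)$. It is parabolic, since bounded psh functions extend across proper analytic subsets of the normal space $\tilde X$.

Let $X'\to X$ be any finite \'etale cover. Its Albanese morphism $X'\to A$ lifts to an equivariant map $Y\to\C^q$ whose image lies in no affine hyperplane. By (\ref{hilbert}), $X'\to A$ is surjective. Since $b_1(X')=2q$ \cite[Sec.~4]{CHK13}, we get $b_1(X')\le2\dim X$. Choose a Galois cover $X'$ with maximal $b_1$ and put $G=\pi_1(X')$. Then (1) holds.

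To prove (3), let $\pi$ be a unitary representation of $G$ on $\cH$, and take a cocycle that is not a limit of coboundaries. Choose a smooth map $F:Y\to\cH$ equivariant for the corresponding affine action. We view $dF$ as a form on the compact manifold $Y/G$ with values in a flat Hilbert bundle. Let $\sigma$ be its component orthogonal to the closure of the exact forms. Then $\sigma$ is harmonic, and it is nonzero by the choice of the cocycle. On $Y$ it is a limit of exact forms, so $\sigma=dh$ for some $h:Y\to\cH$. By the K\"ahler identities $\partial h$ and $\bar\partial h$ are closed, so $h$ is pluriharmonic. Replacing $\cH$ by its conjugate if necessary, we may assume that $\partial h\ne0$.

The holomorphic form $\partial h$ is exact on $Y$. Indeed, let $Z$ be a fiber of $Y\to\tilde X$. It is compact and connected, so $h$ is constant on it. Thus local primitives of $\partial h$ are locally constant on $Z$, and those that vanish on $Z$ glue together near $Z$. So $\partial h$ has primitives over small open subsets of $\tilde X$, and $\tilde X$ is simply connected.

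A primitive $f:Y\to\cH$ is nonconstant, holomorphic, and equivariant for an affine action with linear part $\pi$. Normalize it to vanish at some point and let $V\ne0$ be the closed span of its image. By (\ref{hilbert}), $V$ is finite dimensional and a normal subgroup $G_0\subset G$ of finite index acts on it by translations $b:G_0\to V$. These span $V$, since holomorphic functions on $Y/G_0$ are constant. As $b_1(G_0)=b_1(G)$, conjugation by $G$ is trivial on $H_1(G_0,\mathbb Q)$. Therefore
\[
\pi(\gamma)b(\gamma_0)=b(\gamma\gamma_0\gamma^{-1})=b(\gamma_0)\quad\text{for }\gamma\in G,\ \gamma_0\in G_0 .
\]
So $V$ consists of invariant vectors, which proves (3).

Finally let $\bar G$ be an infinite quotient of $G$. It is amenable by (\ref{growth}), so it does not have property (T). A finitely generated group without property (T) has a unitary representation $\cH$ with $\overline H{}^1\ne0$ \cite{Shl00}. Now $\overline H{}^1(\bar G,\cH)$ injects into $\overline H{}^1(G,\cH)$. By (3), the orthogonal complement of the invariant vectors contributes nothing. Hence $\operatorname{Hom}(\bar G,\C)\ne0$, which proves (2).
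\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\pi_1(X)$ is finite, then the universal cover is compact, hence parabolic. The converse is (\ref{main}.2).
\end{proof}

Next we justify the assertions made in (\ref{open}).

\begin{say}\label{linear}
Suppose that $X'\to A$ is surjective and that $\pi_1(X')\to\pi_1(A)$ has finite kernel. Then $Y\to\C^q$ is proper and surjective. A bounded psh function on $Y$ is constant on the connected components of the fibers. Outside an analytic subset of $\C^q$, it descends to a psh function on the Stein factorization, and (\ref{trace}) shows that it is constant. So $\tilde X$ is parabolic.

Conversely, suppose that $\tilde X$ is parabolic and $\pi_1(X)$ is linear or solvable. By (\ref{growth}) we may choose $X'$ such that $G=\pi_1(X')$ is nilpotent. We then argue as in \cite{Cam95}. Since $Y/G\to A$ is surjective, the map $\Lambda^2H^1(G,\mathbb Q)\to H^2(G,\mathbb Q)$ is injective. So $[G,G]/[G,[G,G]]$ is finite, and therefore $[G,G]$ is finite. Thus $G\to\pi_1(A)$ has finite kernel.
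\end{say}

\section{Auxiliary results}

It remains to construct cones in infinite dimension and to reduce to maps of maximal rank. The first is the more important point.

\begin{proposition}\label{gauss}
Let $X$ be a smooth projective variety and $Y\to X$ a Galois cover with group $\Gamma$. Let $f:Y\to\cH$ be a holomorphic map to a separable Hilbert space, with $f(\gamma y)=\pi(\gamma)f(y)+b(\gamma)$, where $\pi$ is unitary and has no nonzero finite dimensional subrepresentation. If $f$ is an immersion at a general point, then it has enough cones.
\end{proposition}

\begin{proof}
Let $L$ be an ample line bundle on $X$ with a metric of curvature form $\omega>0$.

{\it Step 1: Random maps to an elliptic curve.} We use the Gaussian construction \cite[Sec.~A.7]{BHV08}. It gives a probability space $\Omega_0$ with a measure preserving $\Gamma$-action, and a linear isometry $\xi\mapsto\xi^\flat$ from $\cH$ onto a space of complex Gaussian variables, such that $(\pi(\gamma)\xi)^\flat(\gamma g)=\xi^\flat(g)$. The action is ergodic because $\pi$ has no finite dimensional subrepresentation.

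Write $f=\sum f_je_j$ in an orthonormal basis and put $\ell_g=\sum f_j\,e_j^\flat(g)$. Almost surely this series converges locally in $L^2$, so $\ell_g$ is holomorphic. The supremum of $|d\ell_g|$ on a compact set has finite moments of all orders.

Let $J=\C/\Z[i]$ and $\Omega=\Omega_0\times J$. The formula $\gamma(g,z)=\bigl(\gamma g,\,z-b(\gamma)^\flat(\gamma g)\bigr)$ defines a measure preserving action on $\Omega$. For $x=(g,z)$ put $\ell_x=\ell_g$ and
\[
F_x=\ell_g+z:Y\to J .
\]
Then $F_{\gamma x}(\gamma y)=F_x(y)$.

Let $M$ be a line bundle of degree $2$ on $J$, with a metric of curvature $\kappa\,\ddc|z|^2$ for a constant $\kappa>0$. It has two sections $\sigma_1,\sigma_2$ without common zeros. Let $H_k$ and $H_{k,x}$ be the spaces of $L^2$ holomorphic sections on $Y$ of $L^k$ and $L^k\otimes F_x^*M$. Consider the bounded operators
\[
T_x:H_k\oplus H_k\to H_{k,x},\qquad (s_1,s_2)\mapsto s_1F_x^*\sigma_1+s_2F_x^*\sigma_2 .
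\]

{\it Step 2: For $k\gg0$, almost every $T_x$ has a kernel.} Let $B_k$ and $B_{k,x}$ be the Bergman functions of $H_k$ and $H_{k,x}$, and let $D\Subset Y$ be a Borel fundamental domain. Let $\beta_k(g,y)$ be the value at $y$ of the Bergman function of $L^k\otimes F_x^*M$ on a ball of small fixed radius around $y$. It depends only on the curvature $k\omega+\kappa\,\ddc|\ell_g|^2$, hence not on $z$. Clearly $B_{k,x}(y)\le\beta_k(g,y)$.

By H\"ormander's peak sections \cite{Tia90} and the local Morse inequality \cite{Ber04}, there is one constant $c_n>0$ such that
\[
\liminf_k k^{-n}B_k(y)\ge c_n,\qquad \limsup_k k^{-n}\beta_k(g,y)\le c_n .
\]
Let $\Lambda(g)$ be the supremum of $|d\ell_g|^2$ on a fixed large neighborhood of $\overline D$. The submean value inequality on balls of radius $c(k+\Lambda)^{-1/2}$ gives $\beta_k\le C(k+\Lambda)^n$ on $D$. Since $\Lambda^n$ is integrable, Fatou's lemma yields a $k$ with
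\[
\E\int_D\beta_k<2\int_DB_k .
\tag{\ref{gauss}.1}
\]

Let $\Omega'$ be the invariant set on which $T_x$ is injective. There $V_x=\lim_{\epsilon\to0}T_x(T_x^*T_x+\epsilon)^{-1/2}$, a strong limit, is a measurable equivariant family of isometric embeddings. Extend $V_x$ by zero on the orthogonal complement of $H_k\oplus H_k$ in the space of all $L^2$ sections. In the Hilbert--Schmidt norm,
\[
\sum_\gamma\|1_{\gamma D}V_x1_D\|^2=2\int_DB_k,\qquad
\sum_\gamma\|1_DV_x1_{\gamma D}\|^2\le\int_DB_{k,x}.
\]
By equivariance $\|1_{\gamma D}V_x1_D\|=\|1_DV_{\gamma^{-1}x}1_{\gamma^{-1}D}\|$. So the two sums have the same integral over $\Omega'$. The measure of $\{z:(g,z)\in\Omega'\}$ is an invariant function of $g$, so by ergodicity it equals $\mathbb P(\Omega')$ almost everywhere. Hence
\[
2\,\mathbb P(\Omega')\int_DB_k\le\mathbb P(\Omega')\;\E\int_D\beta_k ,
\]
and (\ref{gauss}.1) gives $\mathbb P(\Omega')=0$.

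{\it Step 3: The cones.} Choose measurably a nonzero element of $\ker T_x$. It has the form $(s_xF_x^*\sigma_2,-s_xF_x^*\sigma_1)$ for a holomorphic section $s_x$ of $L^k\otimes F_x^*M^{-1}$. The elements of $H_k$ are bounded, so $s_x$ is bounded and we may assume that $|s_x|\le1$. We have
\[
\ddc\log|s_x|^2\ge\kappa\,\ddc|\ell_x|^2-k\omega .
\]
The form $\theta$ descends to $X$, is semipositive and has positive volume. By \cite{DP04} there is a quasi-psh function $w_0\le0$ on $X$ with $\ddc w_0\ge\omega-C_0\theta$ for some $C_0>0$. Put
\[
w_x=\kappa^{-1}\bigl(\log|s_x|^2+kw_0\bigr),\qquad c_1=kC_0/\kappa,\qquad c_2=c_1+1 .
\]
Then (\ref{cones}.1) holds. Since $\xi^\flat$ is a complex Gaussian variable of variance $|\xi|^2$, so do (\ref{cones}.3), with $p=e^{-c_2}$, and (\ref{cones}.4).

Finally replace $\Omega$ by a subset of measure at least $1-p/2$ on which $\|w_x\|_{L^1(D)}$ is bounded, and normalize the measure. This achieves (\ref{cones}.2) and only changes the constants in (\ref{cones}.3) and (\ref{cones}.4).
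\end{proof}

\begin{lemma}\label{trace}
Let $q:Y_1\to Y_2$ be a finite \'etale map of complex manifolds and $u$ a bounded psh function on $Y_1$. If the sums of $e^u$ and of $e^{2u}$ over the fibers of $q$ are constant, then $u$ is locally constant.
\end{lemma}

\begin{proof}
If a sum of psh functions is constant, then every summand is pluriharmonic. So both $h=e^u$ and $h^2$ are pluriharmonic, and thus $|\partial h|^2=0$.
\end{proof}

\begin{proposition}\label{reduction}
Let $X,Y,\Gamma,f$ be as in (\ref{hilbert}), with $\cH\ne0$ and $\mathcal T(f)=0$. Let $\Gamma_1$ be the image of $\Gamma$ in the isometry group of $\cH$. Then there are a smooth projective variety $X_1$, a parabolic Galois cover $Y_1\to X_1$ with group $\Gamma_1$, and an equivariant holomorphic map $f_1:Y_1\to\cH$ that is an immersion at a general point and has $\mathcal T(f_1)=0$.
\end{proposition}

\begin{proof}
Quotients of $Y$ are parabolic, so we may assume that $\Gamma=\Gamma_1$. The image of any nonempty open subset of $Y$ has dense affine span. Hence an element of $\Gamma$ that fixes such an image pointwise is trivial.

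Let $r\ge1$ be the maximal rank of $df$. We may assume that $r<n=\dim X$. The set $X^\circ=Y^\circ/\Gamma$ is Zariski open in $X$, and $\ker df$ defines a foliation $\mathcal F$ on it. Near $y\in Y^\circ$, the map $f$ is a submersion onto a germ $W_y$ of an $r$-dimensional submanifold of $\cH$. This germ is constant along the leaves, $W_{\gamma y}=\gamma W_y$, and the induced metric on $W_y$ is real analytic.

We need the following rigidity property. Let $W\subset\cH$ be a submanifold and $g$ an affine isometry that takes the germ $(W,x)$ to the germ $(W,x')$. Then
\[
g\circ\exp_x=\exp_{x'}\circ\,dg
\tag{\ref{reduction}.1}
\]
on every ball around $0$ on which both sides are defined, because both are real analytic. So, for $x,x'$ in a compact subset of $W$, the map $g$ sends a ball of fixed radius around $x$ into $W$, and on this ball it depends analytically on its $1$-jet at $x$.

{\it Step 1: Discreteness.} Let $W$ represent $W_y$ and let $W_0\subset W$ be a sufficiently small ball around $f(y)$. We claim that only finitely many $\gamma\in\Gamma$ take a germ of $W$ at a point of $W_0$ to another such germ.

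Otherwise there are distinct such elements $\gamma_j$ whose base points and $1$-jets converge. By (\ref{reduction}.1), the elements $g_j=\gamma_{j+1}^{-1}\gamma_j\ne1$ map $W_0$ into $W$ and converge there to the identity. Let $\epsilon_j>0$ be the distance from the $1$-jet of $g_j$ at $f(y)$ to that of the identity. Along a subsequence, $(g_j-\mathrm{id})/\epsilon_j$ converges on $W_0$ to a nonzero holomorphic Killing field.

Consider the set of $y'\in Y^\circ$ such that the $g_j$ eventually map a fixed neighborhood of $f(y')$ in $W_{y'}$ into $W_{y'}$, with $(g_j-\mathrm{id})/\epsilon_j$ converging there to a Killing field. By (\ref{reduction}.1) this set is open and closed, so it is all of $Y^\circ$. Thus the holomorphic maps
\[
(g_j\circ f-f)/\epsilon_j:Y\to\cH
\]
converge locally uniformly on $Y^\circ$. By the maximum principle they converge on $Y$.

Let $\mathfrak k$ be the complex span of the holomorphic maps $\nu:Y\to\cH$ that, near each $y'\in Y^\circ$, are the composite of $f$ with a Killing field of $W_{y'}$. We have shown that $\mathfrak k\ne0$. A Killing field is determined by its $1$-jet, so $\mathfrak k$ is finite dimensional. The group $\Gamma$ acts on it by $\nu\mapsto\pi(\gamma)\circ\nu\circ\gamma^{-1}$, where $\pi$ is the linear part of the action. By (\ref{growth}) the image of this representation is almost nilpotent. So a finite index subgroup $\Gamma_0$ has a common eigenvector $\nu\ne0$.

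The group $\Gamma_0$ changes $\log|\nu|^2$ by additive constants. Hence $\ddc\log|\nu|^2$ is an exact positive current on the compact K\"ahler manifold $Y/\Gamma_0$, and it vanishes. Where $\nu\ne0$ it is the pull-back of the Fubini--Study form of $\mathbb P(\cH)$. So $\nu$ takes its values in a fixed line. This line lies in $\mathcal T(f)$, a contradiction.

{\it Step 2: The leaves are algebraic.} Take a small flow box in $Y^\circ$ over $W_0$. If two of its points $y',y''$ project to the same leaf in $X^\circ$, then $\gamma W_{y'}=W_{y''}$ for some $\gamma$. By Step 1 there is an $m$ such that each leaf of $\mathcal F$ meets the image of the box in at most $m$ plaques. In particular the leaves are closed in $X^\circ$.

Let $L_z$ be the leaf corresponding to $z\in W_0$. The transverse volume form $\theta^r$ is invariant under holonomy, so the coarea formula gives
\[
\int_{W_0}\Bigl(\int_{L_z}\omega^{n-r}\Bigr)\theta^r\le m\int_X\theta^r\wedge\omega^{n-r}<\infty .
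\]
Thus almost every leaf has finite volume, and by Bishop's theorem \cite{Bis64} its closure is algebraic. The Chow variety has countably many components, and tangency to $\mathcal F$ is a closed condition. Hence $\mathcal F$ is defined by a dominant rational map $q:X\dashrightarrow Z$ with irreducible general fiber.

{\it Step 3: A multisection.} Let $X_1\subset X$ be a general complete intersection of dimension $r$ of very ample divisors. Its preimage $Y_1\subset Y$ is connected by the Lefschetz theorem. At a general point $Y_1$ is transverse to the leaves, so $f_1=f|_{Y_1}$ is an immersion there, with the same image germ as $f$. In particular $\mathcal T(f_1)=0$. It remains to prove that $Y_1$ is parabolic.

Choose dense Zariski open sets $X'\subset X^\circ$ and $Z'\subset Z$ such that $q:X'\to Z'$ is smooth and topologically locally trivial with connected fibers, and $X_1\cap X'\to Z'$ is finite \'etale. Let $Y'\subset Y$ be the preimage of $X'$. Over a small ball in $Z'$, each component of $Y'$ is topologically the product of the ball and a connected cover of the fiber, and $f$ is constant along the second factor. The stabilizer of such a component fixes its image under $f$ pointwise, so it is trivial. Thus the fibers of $q$ lift isomorphically to $Y'$. Their lifts are the fibers of a submersion $Y'\to Y_2$ onto a covering space of $Z'$, and $Y_1\cap Y'\to Y_2$ is finite \'etale.

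Let $u$ be a bounded psh function on $Y_1$. The sums of $e^u$ and of $e^{2u}$ over the fibers are bounded psh functions on $Y_2$. Their pull-backs to $Y'$ extend across the analytic set $Y\setminus Y'$, so they are constant. By (\ref{trace}), $u$ is constant.
\end{proof}

\end{document}
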